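\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\occ}{\operatorname{occ}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\eps}{\epsilon}
\newcommand{\bw}{\mathbf w}
\newcommand{\inv}[1]{(\ZZ/#1\ZZ)^\times}
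\newcommand{\smallmat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}

\begin{document}
\title[Gaussian fluctuations of divergent orbits]{Gaussian fluctuations of
divergent orbits and of continued fractions with a fixed denominator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a central limit theorem, with a rate of convergence and with Gaussian
tail asymptotics, for integrals along the divergent diagonal orbits of a single
large discriminant in the space of planar lattices. Correspondingly, the length
and the digit statistics of the continued fraction of $p/q$ are asymptotically
normal when $p$ is random and $q$ is fixed. There is no average over $q$ and no
condition on its factorization.

The same method removes the average over the denominator from the known limit
laws for the largest partial quotient, the sum of the partial quotients and the
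Dedekind sum.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Continued fractions with a fixed denominator}

Our first result concerns the continued fraction expansion (c.f.e) of a random
fraction with a given denominator. Let $T(s)=\{1/s\}$ be the Gauss map and let
$d\nu=((1+s)\ln2)^{-1}ds$ be the Gauss--Kuzmin measure. For a rational
$s\in(0,1)$ write $\len(s)$ for the length of its c.f.e. For a finite nonempty
string $\bw$ of positive integers, let $\occ_\bw(s)$ count the occurrences of
$\bw$ in that c.f.e, and let $\nu(\bw)$ be the measure of the set of numbers
whose c.f.e begins with $\bw$. We write $\PP_q$ and $\EE_q$ for probability and
expectation when $s=p/q$ and $p$ is uniform in $\inv q$.

David and Shapira \cite[Theorem 1.1]{DS} proved a law of large numbers: as
$q\to\infty$, in $\PP_q$-probability,
\[
\frac{\len(s)}{\ln q}\to\frac{12\ln2}{\pi^2},\qquad
\frac{\occ_\bw(s)}{\len(s)}\to\nu(\bw).
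\]
We determine the fluctuations around these limits. Let $\Phi$ be the standard
normal distribution function. We say that a real function $Z$ on the rationals
of $(0,1)$ satisfies the \emph{Gaussian estimate with drift $m$} if there are
$\sigma,c,C>0$ such that the variable
\[
X_q=\frac{Z(p/q)-m\ln q}{\sigma\sqrt{\ln q}}
\]
satisfies, for both signs, all $q\ge C$ and all $0\le x\le c\sqrt{\ln q}$,
\begin{equation}\label{eq:gauss}
\left|\ln\frac{\PP_q(\pm X_q\ge x)}{1-\Phi(x)}\right|
\le C(1+x)^2\left(\frac{1+x}{\sqrt{\ln q}}\right)^{1/120}.
\end{equation}

\begin{theorem}\label{thm:cfe}
The Gaussian estimate holds for
\begin{enumerate}
\item $Z=\len$, with drift $12\ln2/\pi^2$;
\item $Z=\occ_\bw$, with drift $\nu(\bw)\cdot12\ln2/\pi^2$;
\item $Z=\occ_\bw-\nu(\bw)\len$, with drift $0$.
\end{enumerate}
\end{theorem}

The single inequality \eqref{eq:gauss} contains the following more familiar
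statements.

\begin{corollary}\label{cor:cfe}
Let $Z$ be as in Theorem~\ref{thm:cfe}.
\begin{enumerate}
\item $\sup_{x\in\RR}|\PP_q(X_q\le x)-\Phi(x)|\ll(\ln q)^{-1/240}$.
\item All moments of $X_q$ converge to those of the standard normal law. In
particular the variance of $Z$ under $\PP_q$ is $(\sigma^2+o(1))\ln q$.
\item For all small $\delta>0$ and all $q\ge q_0(\delta)$,
\[
\PP_q\left(\left|\frac{Z}{\ln q}-m\right|\ge\delta\right)
=q^{-\frac{\delta^2}{2\sigma^2}\left(1+O(\delta^{1/120})\right)}.
\]
\end{enumerate}
\end{corollary}

For a fixed denominator, the mean of $\len$ was computed by Heilbronn
\cite{Hei}; see \cite{BF} for a refined error term. Bykovskii \cite{By} bounded
the variance by $O(\ln q)$, with $p$ running over all residues. The strongest
previous form of the theorem of \cite{DS} known to us is due to David, Kim, Mor
and Shapira \cite[Theorem 1.2]{DKMS}. They bound the probability of a deviation
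$\delta$ by $q^{-\alpha}$ for an unspecified $\alpha=\alpha(\delta)>0$, and ask
how $\alpha$ depends on $\delta$. Part (3) gives the best exponent
asymptotically as $\delta\to0$.

With an additional average over $q\le Q$, the central limit theorem was proved
by Hensley \cite{He94} for the length, and by Baladi and Vall\'ee \cite{BaV} and
Bettin and Drappeau \cite{BD} for more general statistics. Aistleitner, Borda
and Hauke \cite[\S1]{ABH} record the case of a fixed denominator as an open
problem.

\begin{remark}
Averaging part (1) over $q$ shows that for $Z=\len$ the number $\sigma^2$ is
Hensley's constant. We have not optimized the exponents. The averaged theorem of
\cite{BaV} has the rate $(\ln Q)^{-1/2}$ and comes with a local limit theorem.
We obtain neither of these for a fixed denominator.
\end{remark}

\subsection{Large partial quotients}

Statistics dominated by a few large digits are not Gaussian, but the method
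applies to them too. Let $a_1,a_2,\dots$ be the digits of $p/q$, let $D(p/q)$ be
the Dedekind sum and let $\gamma_0$ be Euler's constant.

\begin{theorem}\label{thm:heavy}
The following hold under $\PP_q$, as $q\to\infty$ through all integers.
\begin{enumerate}
\item $\PP_q(\max_ja_j\le t\ln q)\to\exp(-12/(\pi^2t))$ for every $t>0$.
\item $\frac1{\ln q}\sum_ja_j-\frac{12}{\pi^2}(\ln\ln q-\gamma_0)$ converges to
the stable law with characteristic function
$\exp(-\frac6\pi|t|-\frac{12}{\pi^2}it\ln|t|)$.
\item $2\pi D(p/q)/\ln q$ converges to the standard Cauchy law.
\end{enumerate}
\end{theorem}

When the fraction is drawn uniformly from all reduced fractions of denominator
at most $q$, these three statements are theorems of Hensley \cite{He91}, Bettin
and Drappeau \cite{BD} and Vardi \cite{Vd} respectively, and we use them in that
form. For a fixed denominator, tail bounds were proved in \cite{ABH}, where the
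existence of each of the three limit laws is left open.

\subsection{Divergent geodesics}

Let $X_2=\SL_2(\ZZ)\backslash\SL_2(\RR)$, with identity coset $x_0$ and
invariant probability measure $\mu_{Haar}$, and put
\[
a(t)=\smallmat{e^{-t/2}&0\\0&e^{t/2}},\qquad
u_s=\smallmat{1&s\\0&1},\qquad v_s=\smallmat{1&0\\s&1}.
\]
The orbits $x_0u_{p/q}a(t)$, $p\in\inv q$, are the divergent orbits of
discriminant $q^2$. Their segments $0\le t\le2\ln q$ equidistribute by
\cite[Theorem 1.5 and Corollary 1.6]{DS}. Call $F:X_2\to\RR$ \emph{Lipschitz} if
it is bounded and $|F(xg)-F(x)|\ll\|g-I\|$ for $x\in X_2$ and $g\in\SL_2(\RR)$.
Set
\[
Z_F(p/q)=\int_0^{2\ln q}F(x_0u_{p/q}a(t))\,dt.
\]

\begin{theorem}\label{thm:geo}
Let $F$ be Lipschitz. Either $Z_F(p/q)-2\mu_{Haar}(F)\ln q$ is bounded over all
reduced fractions, or $Z_F$ satisfies the Gaussian estimate with drift
$2\mu_{Haar}(F)$, together with the conclusions of Corollary~\ref{cor:cfe}. The
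second alternative holds whenever $F$ has compact support and
$\mu_{Haar}(F)\neq0$.
\end{theorem}

As a consequence we get an effective version of the equidistribution theorems
for subsets of numerators, \cite[Theorem 1.7]{DS} and its strengthening in
\cite{DKMS}.

\begin{corollary}\label{cor:subsets}
For Lipschitz $F$, every $q\ge2$ and every nonempty $\Lambda\subset\inv q$,
\[
\left|\frac1{|\Lambda|}\sum_{p\in\Lambda}\frac{Z_F(p/q)}{2\ln q}
-\mu_{Haar}(F)\right|
\ll_F\left(\frac{1+\ln(\varphi(q)/|\Lambda|)}{\ln q}\right)^{1/2}.
\]
\end{corollary}

\subsection{A common framework}

Theorems~\ref{thm:cfe} and~\ref{thm:geo} are instances of one statement. Each
rational in $(0,1)$ has exactly one expansion $[a_1,\dots,a_{2k}]$ of even
length, if we allow the last digit to be $1$.

\begin{definition}\label{def:add}
A \emph{potential} is a real function $f$ on the irrationals of $(0,1)$ for
which there are $C>0$ and $\theta<1$ such that
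$|f(\xi)|\le C\ln(2a_1(\xi)a_2(\xi))$, and $|f(\xi)-f(\xi')|\le C\theta^k$
whenever $\xi,\xi'$ share their first $2k\ge2$ digits. Write
$f_k=\sum_{j<k}f\circ T^{2j}$. A function $Z$ on the rationals of $(0,1)$ is an
\emph{additive statistic} with potential $f$ if
\[
Z([a_1,\dots,a_{2k}])=f_k(\xi)+O(1)
\]
uniformly over all $k$, all digits, and all irrationals $\xi$ beginning with
$a_1,\dots,a_{2k}$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $Z$ be an additive statistic with potential $f$, and let
$m=\frac{\ln2}{\zeta(2)}\int f\,d\nu$. If $Z(p/q)-m\ln q$ is unbounded over the
reduced fractions, then $Z$ satisfies the Gaussian estimate with drift $m$.
\end{theorem}

Additive statistics form a vector space, so any finitely many of them are
jointly asymptotically normal, by the Cram\'er--Wold device.

For $s=p/q$ put $s^*=p'/q\in(0,1)$, where $pp'\equiv-1\pmod q$. The even
expansion of $s^*$ is that of $s$ read backwards. The arithmetic input to
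Theorem~\ref{thm:main} is that $s$ and $s^*$ look independent at all scales
somewhat coarser than $1/q$.

\begin{theorem}\label{thm:indep}
There is an absolute $c>0$ such that the following holds for all $q\ge2$ and
$0<\eps<1$. If each of $E,E'\subset[0,1)$ is a union of at most $q^{1-\eps}$
intervals, then, with an absolute implied constant,
\[
\big|\PP_q(s\in E,\ s^*\in E')-|E||E'|\big|
\ll\frac q{\varphi(q)}\,q^{-c\eps^{30}}.
\]
\end{theorem}

Estimates of this type are not new. Moshchevitin, Murphy and Shkredov \cite{MMS}
derived them from the Bourgain--Gamburd method \cite{BG} for prime and certain
other moduli, and applied them to the two ends of a c.f.e in connection with
Zaremba's conjecture. Shkredov \cite{Sh} developed this further, and Zhang
\cite{Zh} treats all moduli by means of a new product theorem for
$\SL_2(\ZZ/q\ZZ)$. We need all moduli, with $\eps$ allowed to tend to $0$. We
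give a proof in which the only product theorem used is Helfgott's \cite{Hel} for
prime fields. The preprints \cite{Sh,Zh} are not used.

\subsection{Structure of the paper and outline of the proofs}

In \S\ref{sec:main} we deduce Theorem~\ref{thm:main} from
Theorem~\ref{thm:indep}. Almost half of the c.f.e of $s$ is determined by the
position of $s$ at scale $q^{\eps-1}$, and almost all of the other half by the
position of $s^*$. This use of reversal is classical, and appears in
\cite{Hei,DS,ABH}. By Theorem~\ref{thm:indep}, an additive statistic of the two
ends behaves as it would for two independent random reals. The middle of the
expansion is not described by that theorem. We show that its contribution is of
lower order, outside a set much smaller than the Gaussian tail in question.

In \S\ref{sec:indep} we prove Theorem~\ref{thm:indep} by a spectral estimate in
$\SL_2(\ZZ/q\ZZ)$. An induction on divisors, of the kind introduced by Varj\'u
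\cite{Vj}, reduces that estimate to moduli with at most three prime factors.
These are treated in Appendix~\ref{app}. In \S\ref{sec:apps} we derive the other
results stated above.

\section{Proof of the main theorem}\label{sec:main}

In this section we assume Theorem~\ref{thm:indep} and prove
Theorem~\ref{thm:main}. We fix notation in \S\ref{ss:words}, recall the theory
for random reals in \S\ref{ss:reals}, and bound rare events under $\PP_q$ in
\S\ref{ss:rare}. The proof itself is in \S\ref{ss:middle}. Constants may depend
on the statistic under discussion. We often use $q/\varphi(q)\ll\ln\ln q$.

\subsection{Words}\label{ss:words}

A \emph{letter} is a pair of positive integers, and a \emph{word} is a finite
string of letters. We identify a word $w=(a_1,\dots,a_{2k})$ of $|w|=k$ letters
with the rational $[a_1,\dots,a_{2k}]$. The empty word is identified with $0$,
and every statistic is set to $0$ there. Let $p_j/q_j$ be the convergents of
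$w$, and put
\[
K(w)=q_{2k},\qquad
\gamma_w=\smallmat{p_{2k-1}&p_{2k}\\q_{2k-1}&q_{2k}}\in\SL_2(\ZZ),\qquad
I_w=\gamma_w\cdot[0,1).
\]
A number, rational or not, lies in $I_w$ exactly when its word begins with $w$.
At most $Q^2$ words have $K(w)\le Q$, and
\begin{equation}\label{eq:K}
K(w)K(w')\le K(ww')\le2K(w)K(w'),\qquad
\tfrac12K(w)^{-2}\le|I_w|\le K(w)^{-2}.
\end{equation}

Let $w^*=(a_{2k},\dots,a_1)$. Passing from $\gamma_w$ to $\gamma_{w^*}$
interchanges $p_{2k}$ and $q_{2k-1}$. Hence $K(w^*)=K(w)$, and since
$p_{2k}q_{2k-1}\equiv-1\pmod{q_{2k}}$, this operation is the involution
$s\mapsto s^*$ of the introduction. It preserves $\PP_q$. Moreover
\begin{equation}\label{eq:rev}
\nu(I_w)=\log_2\frac{q_{2k}(p_{2k}+p_{2k-1}+q_{2k}+q_{2k-1})}
{(q_{2k}+q_{2k-1})(q_{2k}+p_{2k})}=\nu(I_{w^*}).
\end{equation}

The function $r(\xi)=-\ln(\xi\cdot T\xi)$ is a potential, and
\begin{equation}\label{eq:r}
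r_k(\xi)=\ln(q_{2k}+q_{2k-1}T^{2k}\xi),\qquad
\chi:=\int r\,d\nu=\frac{\zeta(2)}{\ln2}.
\end{equation}
So $\ln K$ is an additive statistic with potential $r$. Finally,
Definition~\ref{def:add} and \eqref{eq:K} show that every additive statistic $Y$
satisfies
\begin{equation}\label{eq:quasi}
Y(ww')=Y(w)+Y(w')+O(1),\qquad |Y(w)|\ll\ln K(w).
\end{equation}

\subsection{Random real numbers}\label{ss:reals}

The next lemma is the classical output of the transfer operator method
\cite{AD,HH}. We indicate why its hypotheses hold here.

\begin{lemma}\label{lem:spectral}
Let $h$ be a potential with $\int h\,d\nu=0$. There is a disc $|z|\le z_0$ on
which, for all $k\ge1$, the function $\ln\int e^{zh_k}d\nu$ is holomorphic and
equals $kP(z)+O(1)$. Here $P$ is holomorphic, $P(0)=P'(0)=0$ and $P''(0)\ge0$.
If $P''(0)=0$ then the functions $h_k$ are uniformly bounded.

Also, for some $\rho<1$, the image of Lebesgue measure under $T^{2k}$ has
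density $1+O(\rho^k)$ with respect to $\nu$.
\end{lemma}

\begin{proof}
The map $T^2$ is a Gibbs--Markov map with full branches. Its transfer operator
with respect to $\nu$ is $\cL\phi=\sum_bJ_b\cdot\phi\circ\gamma_b$, where $b$
runs over letters, $J_b\asymp K(b)^{-2}$, and the $\ln J_b$ are uniformly
Lipschitz. Take $\theta<1$ close to $1$, and let $\mathcal B$ be the Banach
space of bounded functions whose oscillation on $I_w$ is $O(\theta^{|w|})$. Then
$\|\cL^k\phi-\int\phi\,d\nu\|_{\mathcal B}\ll\rho^k\|\phi\|_{\mathcal B}$ for
some $\rho<1$ \cite[\S1]{AD}. This gives the last assertion.

The operator $\phi\mapsto\cL(h^j\phi)$ has norm
$\ll\sum_bK(b)^{-2}(C\ln K(b))^j$, and $\sum_bK(b)^{-3/2}<\infty$. Hence
$\cL_z=\cL(e^{zh}\,\cdot)$ is holomorphic in $z$ near $0$. Perturbation of the
simple leading eigenvalue gives
\[
\int e^{zh_k}d\nu=\int\cL_z^k1\,d\nu=e^{kP(z)}\big(A(z)+O(\rho_1^k)\big),
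\]
with $A$ holomorphic, $A(0)=1$ and $\rho_1<1$. After shrinking the disc we may
take logarithms. By Cauchy's estimates $h_k$ has mean $kP'(0)+O(1)$, so
$P'(0)=0$, and it has variance $kP''(0)+O(1)$.

Put $\phi=\sum_{j\ge1}\cL^jh\in\mathcal B$ and $\psi=h+\phi-\phi\circ T^2$. Then
$\cL\psi=0$, so the functions $\psi\circ T^{2j}$ are orthogonal and
$P''(0)=\int\psi^2d\nu$. If this vanishes, then $\psi=0$ everywhere by
continuity, and $h_k=\phi\circ T^{2k}-\phi$ is bounded.
\end{proof}

\begin{corollary}\label{cor:tail}
Let $Y$ be an additive statistic whose potential has mean zero. Let $w(\xi)$
consist of the letters of $\xi$ in positions $j+1,\dots,j+k$. For all $j\ge0$,
$k\ge1$ and $y>0$,
\[
\Leb\big\{\xi:\max(|Y(w(\xi))|,|Y(w(\xi)^*)|)\ge y\big\}
\ll\exp\big(-c\min(y^2/k,\,y)\big).
\]
\end{corollary}

\begin{proof}
We have $\Leb\le2\nu$. By invariance of $\nu$ and \eqref{eq:rev}, it suffices to
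bound $\nu(|h_k|\ge y)$, where $h$ is the potential. Apply Markov's inequality,
using $\int e^{zh_k}d\nu\ll e^{Ckz^2}$ for real $|z|\le z_0$.
\end{proof}

We also quote Cram\'er's theorem in its cumulant form.

\begin{lemma}[{see \cite[Lemma 2.3]{SS}}]\label{lem:cramer}
There is an absolute $c>0$ with the following property. Let $U$ have mean $0$
and variance $1$, and suppose that its $j$-th cumulant is at most
$j!\,\Delta^{2-j}$ in absolute value for all $j\ge3$, where $\Delta\ge1/c$. Then
\[
\PP(U\ge x)=(1-\Phi(x))\exp\big(O((1+|x|)^3/\Delta)\big)
\qquad(-1\le x\le c\Delta).
\]
\end{lemma}

\subsection{Rare events}\label{ss:rare}

The two bounds below are crude, but they hold right up to the centre of the
expansion.

\begin{lemma}[Prefixes]\label{lem:prefix}
Let $\mathcal F$ be a family of words of equal length, all with
$K(w)\le\sqrt q$, and let $E=\bigcup_{w\in\mathcal F}I_w$. Then
$\PP_q(E)\le3\frac q{\varphi(q)}|E|$.
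\end{lemma}

\begin{proof}
The intervals are disjoint and have length at least $1/(2q)$. So $I_w$ contains
at most $q|I_w|+1\le3q|I_w|$ multiples of $1/q$.
\end{proof}

\begin{lemma}[Large digits]\label{lem:digit}
Let $1\le k<q$ and $H\ge1$. The number of $p\in\inv q$ such that the word of
$p/q$ has $q_j=k$ and $a_{j+1}\ge H$ for some $j$ is at most $2q/(Hk)$. In
particular $\PP_q(\max_ja_j\ge H)\ll(\ln q)^2/H$.
\end{lemma}

\begin{proof}
For such $p$ we have $0<|kp-p_jq|\le q/q_{j+1}\le q/(Hk)$. Let $d=\gcd(k,q)$. As
$p$ runs over $\ZZ/q\ZZ$, the residue $kp$ takes each multiple of $d$ exactly
$d$ times. There are at most $2q/(Hkd)$ nonzero multiples of $d$ of absolute
value at most $q/(Hk)$. This proves the first claim, and the second follows by
summing over $k$.
\end{proof}

\subsection{Removing the middle}\label{ss:middle}

Let $Z,f,m$ be as in Theorem~\ref{thm:main}. The statistic $Y=Z-m\ln K$ has
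potential $h=f-mr$, which has mean zero. As $Y$ is unbounded, the function $P$
of Lemma~\ref{lem:spectral} has $P''(0)>0$. We define
\[
\sigma^2=P''(0)/\chi .
\]
It suffices to treat the upper tail, since $Z$ may be replaced by $-Z$.

Write $L=\ln q$. Fix $x\ge0$ for which $\eta=(1+x)/\sqrt L$ is smaller than a
small constant; this forces $q$ to be large. Set
\[
\eps=\eta^{1/30},\qquad y=\eps^{1/4}(1+x)\sqrt L,\qquad R=\eps^{-1/2}(1+x)^2 .
\]
Here $\eps$ is the relative size of the part of the word that we discard, and
$y$ is the error we allow for it. Since $(1+x)^2=\eps^{60}L$, we have
\begin{equation}\label{eq:par}
y^2=R\eps L,\qquad R\le y\le\eps^2L,\qquad L^{1/120}\le R\le\eps^{30}L.
\end{equation}
Call a quantity \emph{negligible} if it is $O(e^{-cR})$ for some constant $c>0$.
By \eqref{eq:par}, a negligible quantity times a fixed power of $L$ is
negligible, and so is the error term of Theorem~\ref{thm:indep}. Put
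\begin{equation}\label{eq:n}
Q=q^{(1-\eps)/2},\quad
n=\Big\lfloor\frac{(1-2\eps)L}{2\chi}\Big\rfloor,\quad
n_1=\Big\lceil\frac{(1+\eps)L}{2\chi}\Big\rceil,\quad
g=\lceil\eps n\rceil .
\end{equation}
Let $E$ be the union of the $I_w$ with $|w|=n$ and $K(w)\le Q$. It consists of
at most $q^{1-\eps}$ intervals. Call a word \emph{short} if it has at most
$g+n_1-n$ letters, a number which is $O(\eps L)$.

For $s=p/q$, let $w_1(s)$ be the longest prefix of its word with $K\le\sqrt q$.
We say that $s$ is \emph{good} if
\begin{enumerate}[(a)]
\item $s\in E$;
\item $|w_1(s)|<n_1$;
\item $|Y(w)|\le y$ and $|Y(w^*)|\le y$ for every short word $w$ formed by
consecutive letters of $w_1(s)$;
\item all the digits of the word of $s$ are less than $e^y$.
\end{enumerate}

\begin{lemma}\label{lem:good}
Both $1-|E|$ and $\PP_q(s\text{ is not good})$ are negligible.
\end{lemma}

\begin{proof}
Apply Corollary~\ref{cor:tail} to the statistic $\ln K(w)-\chi|w|$. We have
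$\ln Q-\chi n\ge\eps L/2$ and $\chi n_1-L/2\ge\eps L/2$. Hence the complement of
$E$, and the set of $\xi$ whose first $n_1$ letters have $K\le\sqrt q$, both
have Lebesgue measure $O(e^{-c\eps^2L})$, which is negligible. So the
probability that (a) fails is negligible by Theorem~\ref{thm:indep} with
$E'=[0,1)$. The same holds for (b) by Lemma~\ref{lem:prefix}.

Suppose that (b) holds and (c) fails. Then for some $j+k\le n_1$ with
$k\ll\eps L$, the first $j+k$ letters of $s$ have $K\le\sqrt q$, and the last
$k$ of them violate (c). For fixed $j,k$ this has negligible probability, by
Lemma~\ref{lem:prefix} and Corollary~\ref{cor:tail}, because
$\min(y^2/k,y)\gg R$. There are $O(L^2)$ pairs $j,k$. Finally, (d) is covered by
Lemma~\ref{lem:digit}, since $y\ge R$.
\end{proof}

For a number with at least $n$ letters, let $\beta(\cdot)$ be the word formed by
its letters in positions $g+1,\dots,n$.

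\begin{lemma}\label{lem:cut}
If $s$ and $s^*$ are good then $Y(s)=Y(\beta(s))+Y(\beta(s^*)^*)+O(y)$.
\end{lemma}

\begin{proof}
Write the word of $s$ as $w_1bw_2$, where $w_1=w_1(s)$ and $b$ is a letter. By
(a), $|w_1|\ge n$. Since $K(w_1b)>\sqrt q$, \eqref{eq:K} gives
$K(w_2)<\sqrt q$, so $w_2^*$ is a prefix of $w_1(s^*)$. By (d) we have
$K(b)\le2e^{2y}$, and therefore
\[
K(w_2)\ge\frac q{4K(w_1)K(b)}\ge\frac{\sqrt q}{8e^{2y}}>Q .
\]
As $s^*\in E$, it follows that $|w_2|>n$. So the word of $s$ has the form
\[
\alpha\;\beta(s)\;\kappa\;b\;\kappa'\;\beta(s^*)^*\;\alpha' .
\]
By (b), the words $\alpha,\kappa$ are short subwords of $w_1(s)$, and the
reversals of $\kappa',\alpha'$ are short subwords of $w_1(s^*)$. By (c) each of
these four contributes at most $y$. Also $|Y(b)|\ll\ln K(b)\ll y$. Now use
\eqref{eq:quasi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $V(\cdot)=\lfloor Y(\beta(\cdot))\rfloor$ and
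$V'(\cdot)=Y(\beta(\cdot)^*)$. Both are constant on each of the intervals making
up $E$, and by \eqref{eq:quasi} $V$ takes $O(L)$ values on $E$. For real $t$,
apply Theorem~\ref{thm:indep} to the sets $E\cap\{V=i\}$ and
$E\cap\{V'\ge t-i\}$, and sum over $i$. Since $1-|E|$ is negligible, we get, up
to a negligible error,
\[
\PP_q\big(s,s^*\in E,\ V(s)+V'(s^*)\ge t\big)
=\Leb\times\Leb\big\{V(\xi)+V'(\xi')\ge t\big\}.
\]
The word $\beta(\xi)$ depends only on $T^{2g}\xi$, and $\rho^g$ is negligible.
So by Lemma~\ref{lem:spectral} we may replace $\Leb\times\Leb$ by
$\nu\times\nu$, again with a negligible error. By \eqref{eq:rev}, under $\nu$
both $\beta$ and $\beta^*$ are distributed as the first $n-g$ letters of a
$\nu$-random number.

Let $\Sigma$ be the sum of two independent copies of $h_{n-g}$, each taken under
$\nu$. Combining the above with Lemmas~\ref{lem:good} and~\ref{lem:cut} gives
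\begin{equation}\label{eq:sandwich}
\PP(\Sigma\ge t+Cy)-Ce^{-cR}\le\PP_q(Y\ge t)\le\PP(\Sigma\ge t-Cy)+Ce^{-cR}.
\end{equation}

By Lemma~\ref{lem:spectral} and Cauchy's estimates, $\Sigma$ has mean zero, its
variance is
\[
2(n-g)P''(0)+O(1)=\sigma^2L\,(1+O(\eps)),
\]
and its $j$-th cumulant is $O(Lj!\,z_0^{-j})$. Thus Lemma~\ref{lem:cramer}
applies to $\Sigma/\sqrt{\operatorname{Var}\Sigma}$, with $\Delta\asymp\sqrt L$.
Take $t=x\sigma\sqrt L$. Then
\[
\frac{t\pm Cy}{\sqrt{\operatorname{Var}\Sigma}}=x+O\big(\eps^{1/4}(1+x)\big).
\]
The derivative of $\ln(1-\Phi(u))$ is $O(1+|u|)$, and
$(1+x)^3/\sqrt L=\eta(1+x)^2$. Hence
\begin{equation}\label{eq:final}
\PP(\Sigma\ge t\pm Cy)=(1-\Phi(x))\exp\big(O(\eps^{1/4}(1+x)^2)\big).
\end{equation}
For small $\eps$ the right side of \eqref{eq:final} is $\gg e^{-(1+x)^2}$,
whereas $e^{-cR}\ll\eps\,e^{-(1+x)^2}$. So the additive errors in
\eqref{eq:sandwich} are absorbed into the multiplicative error of
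\eqref{eq:final}. Since $\eps^{1/4}=\eta^{1/120}$, this is \eqref{eq:gauss}.
\end{proof}

\section{A residue and its inverse}\label{sec:indep}

In this section we prove Theorem~\ref{thm:indep}. We state the spectral estimate
in \S\ref{ss:walk}, prove it in \S\ref{ss:induction}, and apply it on the
projective line in \S\ref{ss:line}. All constants are absolute, and $\ell$
denotes a prime.

\subsection{A random walk}\label{ss:walk}

Write $G_d=\SL_2(\ZZ/d\ZZ)$, so that $d^3/2\le|G_d|\le d^3$. The \emph{level} of
an irreducible unitary representation of $G_q$ is the least $d\mid q$ such that
it factors through $G_d$. For a probability measure $\mu$ on $\SL_2(\ZZ)$, let
$\|\mu\|_d$ be the $\ell^2$-norm of its image in $G_d$. By Plancherel's formula,
\begin{equation}\label{eq:planch}
|G_d|\,\|\mu\|_d^2=\sum_{\pi\in\widehat{G_d}}\dim\pi\cdot\|\pi(\mu)\|_{HS}^2 .
\end{equation}

Let $N$ be a power of $2$. Let $\alpha_N$ be the law of $u_{2i}v_{2j}$, with
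$i,j$ independent and uniform in $\{1,\dots,N\}$. Let
$\mu_N=\alpha_N*\check\alpha_N$, where $\check\alpha(g)=\alpha(g^{-1})$. Define
\[
\lambda_N(d)=\max\{\|\pi(\alpha_N)\|:\pi\text{ irreducible of level }d\}.
\]
Note that $\|\pi(\mu_N^{*n})\|=\|\pi(\alpha_N)\|^{2n}$. If $N'\mid N$, then
$\alpha_N$ is an average of two-sided translates of $\alpha_{N'}$, and so
\begin{equation}\label{eq:mono}
\lambda_N(d)\le\lambda_{N'}(d).
\end{equation}

\begin{theorem}\label{thm:gap}
There are $B,N_0$ such that whenever $q>N\ge N_0$,
\[
\lambda_N(q)\le\exp\left(-\frac{\ln N}B\Big(\frac{\ln N}{\ln q}\Big)^{29}\right).
\]
\end{theorem}

We need three lemmas. The first is the multiplicity argument of Sarnak and Xue
\cite{SX}.

\begin{lemma}[Quasirandomness]\label{lem:SX}
If $d$ is large and $\|\mu_N^{*n}\|_d^2\le d^{-2.21}$, then
$\lambda_N(d)^{20n}\le1/d$.
\end{lemma}

\begin{proof}
An irreducible $\pi$ of level $d$ is a tensor product of representations of
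level $\ell^k$, over the prime powers exactly dividing $d$. The kernel of
$G_{\ell^k}\to G_{\ell^{k-1}}$ is generated by the conjugates of
$u_{\ell^{k-1}}$. For $k=1$ this is because $u_1,v_1$ generate $G_\ell$. For
$k\ge2$ the kernel is $\mathfrak{sl}_2(\FF_\ell)$, which is spanned by the
conjugates of $E_{12}=\smallmat{0&1\\0&0}$.

It follows that $\pi(u_1)$ has an eigenvalue $\zeta$ which is a primitive $d$-th
root of unity. Conjugation by diagonal matrices shows that $\zeta^{t^2}$ is an
eigenvalue for every $t\in\inv d$. Therefore
$\dim\pi\ge\varphi(d)2^{-\omega(d)-1}\ge d^{0.99}$ for large $d$. Now
\eqref{eq:planch} gives $\lambda_N(d)^{4n}\le d^{3-2.21-0.99}=d^{-1/5}$.
\end{proof}

\begin{lemma}[Small moduli]\label{lem:small}
If $d\le N$ then $\|\mu_N\|_d^2\le256\,\tau(d)d^{-3}$, where $\tau$ is the
divisor function.
\end{lemma}

\begin{proof}
The measure $\mu_N$ is the law of $u_av_bu_c$, where $a,b,c$ are independent and
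each takes any given residue modulo $d$ with probability at most $4/d$. The
bottom left entry of this matrix is $b$, and the top left entry is $1+ab$. So
the matrix determines $b$ modulo $d$ and leaves at most $\gcd(b,d)$ values for
$a$, each of which determines $c$. Its probability is therefore at most
$64\gcd(b,d)d^{-3}$. The mean of $\gcd(b,d)$ is at most $4\tau(d)$.
\end{proof}

\begin{lemma}[Few prime factors]\label{lem:few}
There are $c_1,C_1>0$ with the following property. Suppose that $d$ is large,
that all its prime factors exceed $d^{1/4}$, and that $16\le N\le d^{c_1}$. Then
$\|\mu_N^{*n}\|_d^2\le d^{-8/3}$ for some positive integer
$n\le C_1\ln d/\ln N$.
\end{lemma}

The proof of Lemma~\ref{lem:few} is given in Appendix~\ref{app}.

\subsection{Induction on the modulus}\label{ss:induction}

The idea, taken from \cite{Vj}, is that equidistribution modulo a large divisor
of $q$ already gives enough flatness modulo $q$ for Lemma~\ref{lem:SX} to apply.

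\begin{proof}[Proof of Theorem~\ref{thm:gap}]
By Lemmas~\ref{lem:SX} and~\ref{lem:small} we can fix $d_0$ such that
$\lambda_N(d)^{20}\le1/d$ whenever $d_0\le d\le N$, and such that
Lemma~\ref{lem:SX} applies for $d\ge d_0$. Take $N_0$ large in terms of $d_0$,
and take $B\ge800$ large. Define the nondecreasing function
\[
n(d)=\begin{cases}20&d\le N,\\ B(\ln d/\ln N)^{30}&d>N.\end{cases}
\]
We prove by induction on $q\ge d_0$ that
\begin{equation}\label{eq:ind}
\lambda_N(q)^{n(q)}\le1/q .
\end{equation}
This is the assertion of the theorem when $q>N$. It is already known for
$q\le N$, so let $q>N$.

\emph{Case 1: $q$ has a divisor $d\in[q^{3/4},q^{7/8}]$.} Put
$n=\lceil\frac54n(d)\rceil\le2n(d)$. Group the representations in
\eqref{eq:planch} by their level $k$. The induction hypothesis gives
\[
|G_d|\,\|\mu_N^{*n}\|_d^2\le\sum_{k\mid d}k^3\lambda_N(k)^{4n}
\le d_0^4+\sum_{k\ge d_0}k^{-2}\le2d_0^4 .
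\]
Projecting a probability measure does not decrease its $\ell^2$-norm, so
\[
\|\mu_N^{*n}\|_q^2\le4d_0^4d^{-3}\le4d_0^4q^{-9/4}\le q^{-2.21}.
\]
By Lemma~\ref{lem:SX}, $\lambda_N(q)^{40n(d)}\le1/q$. Finally
$40n(d)\le n(q)$. For $d\le N$ this holds because $B\ge800$, and for $d>N$
because $40(7/8)^{30}<1$.

\emph{Case 2: there is no such divisor.} Then $q$ has no divisor in
$[q^{1/8},q^{1/4}]$ either. So its prime factors not exceeding $q^{1/4}$ are all
less than $q^{1/8}$. Their product, with multiplicity, is also less than
$q^{1/8}$, since otherwise some partial product would fall in
$[q^{1/8},q^{1/4}]$. Removing them leaves a divisor $d>q^{7/8}$ all of whose
prime factors exceed $q^{1/4}$.

Let $N'$ be the largest power of $2$ not exceeding $\min(N,d^{c_1})$. Then
$N'\ge16$ and $\ln d/\ln N'\ll\ln q/\ln N$. Lemma~\ref{lem:few} gives
$n\ll\ln q/\ln N$ with
\[
\|\mu_{N'}^{*n}\|_q^2\le\|\mu_{N'}^{*n}\|_d^2\le d^{-8/3}\le q^{-7/3}.
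\]
By Lemma~\ref{lem:SX} and \eqref{eq:mono}, $\lambda_N(q)^{20n}\le1/q$. This
implies \eqref{eq:ind} if $B$ is large enough.
\end{proof}

\subsection{The projective line}\label{ss:line}

\begin{proof}[Proof of Theorem~\ref{thm:indep}]
Put $M=q^\eps$. We may assume that $M$ is large, as otherwise the bound is
trivial. Let $N$ be the power of $2$ with $\sqrt M/2<N\le\sqrt M$.

Let $\pi$ be the permutation representation of $G_q$ on
$\ell^2(\PP^1(\ZZ/q\ZZ))$. The chart $\{[k:1]\}$ is preserved by the matrices
$u_a$, and the chart $\{[-1:k']\}$ by the matrices $v_b$. In both cases the
action is by translation. Let $\mathbf 1,\mathbf 1'$ be the indicators of the
two charts. For $0\le k,k'<q$ define
\[
\phi([k:1])=1_E(k/q),\qquad\psi([-1:k'])=1_{E'}(k'/q),
\]
and extend both functions by zero. Put $\phi_0=\phi-|E|\mathbf 1$ and
$\psi_0=\psi-|E'|\mathbf 1'$. All six functions have norm at most $\sqrt q$.
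Since $[k:1]=[-1:k']$ exactly when $kk'\equiv-1\pmod q$,
\begin{equation}\label{eq:two}
\varphi(q)\big(\PP_q(s\in E,s^*\in E')-|E||E'|\big)
=\langle\phi_0,\psi\rangle+|E|\langle\mathbf 1,\psi_0\rangle .
\end{equation}

As $E$ consists of at most $q/M$ intervals,
$\|\pi(u_a)\phi_0-\phi_0\|^2\le2|a|q/M$. The same bound holds for $\psi$ under
$v_a$. Using this for $|a|\le2N$ and averaging, we get
\[
\langle\phi_0,\psi\rangle=\langle\phi_0,\pi(\alpha_N)\psi\rangle+O(qN^{-1/2}).
\]

Decompose $\pi$ according to level. The components of level greater than $N$
contribute at most $q\max_{N<d\le q}\lambda_N(d)$ to the last inner product.
Since $\ln N\ge\frac14\eps\ln q$, Theorem~\ref{thm:gap} bounds this by
$q^{1-c\eps^{30}}$.

Now let $d\mid q$ with $d\le N$. The component of level $d$ consists of
functions which are constant on the fibres of
$\PP^1(\ZZ/q\ZZ)\to\PP^1(\ZZ/d\ZZ)$, because these fibres are the orbits of
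$\ker(G_q\to G_d)$. The support of $\phi_0$ meets at most $d$ fibres. Each of
these meets the first chart in a residue class modulo $d$, and so has at least
$q/d$ points. The sum of $\phi_0$ over such a class is at most $q/M$ in absolute
value, as each interval of $E$ produces an error of at most $1$. So the level
$d$ component of $\phi_0$ has squared norm at most
\[
d\cdot\frac{(q/M)^2}{q/d}=\frac{qd^2}{M^2}.
\]
The sum of these bounds over $d\le N$ is at most $q/N$. Hence the levels
$d\le N$ contribute at most $qN^{-1/2}$.

Altogether $|\langle\phi_0,\psi\rangle|\ll q^{1-c\eps^{30}}$. The same argument
bounds $\langle\mathbf 1,\psi_0\rangle$, with the low levels controlled by
$\psi_0$. The theorem follows from \eqref{eq:two}.
\end{proof}

\section{Back to the Gauss map and the geodesic flow}\label{sec:apps}

We first check that the statistics in the introduction are additive, and then
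derive the corollaries. We end with the proof of Theorem~\ref{thm:heavy}.

\begin{proof}[Proof of Theorem~\ref{thm:cfe}]
The usual expansion and the even expansion of a rational differ only in their
last two digits. So $\len$ is additive with potential $2$. Likewise $\occ_\bw$
is additive with potential $1_J+1_J\circ T$, where $J$ is the set of numbers
beginning with $\bw$. The drifts given by Theorem~\ref{thm:main} are the stated
ones.

It remains to check unboundedness. In (1) and (2) we have $m>0$, while $Z(1/q)$
is bounded. In (3), take the rationals $[a,a,\dots,a]$, where $a\ge2$ is a digit
which does not appear in $\bw$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cfe}]
The argument applies to any additive $Z$ satisfying \eqref{eq:gauss}. For
$0\le x\le\sqrt{\ln\ln q}$, \eqref{eq:gauss} gives
\[
|\PP_q(\pm X_q\ge x)-(1-\Phi(x))|
\ll(1+x)^3e^{-x^2/2}(\ln q)^{-1/240}.
\]
For larger $x$ both tails are $O((\ln q)^{-1/2})$, by monotonicity. This proves
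(1).

For $x\le c'\sqrt{\ln q}$ with $c'$ small, \eqref{eq:gauss} gives
$\PP_q(|X_q|\ge x)\ll e^{-x^2/4}$. By \eqref{eq:quasi} we always have
$|X_q|\ll\sqrt{\ln q}$. Hence, for some $c>0$,
\begin{equation}\label{eq:subg}
\sup_{q\ge2}\EE_q\exp(cX_q^2)<\infty .
\end{equation}
Together with (1) this proves (2). For (3), put $x=\delta\sqrt{\ln q}/\sigma$ in
\eqref{eq:gauss}.
\end{proof}

\begin{lemma}\label{lem:flow}
If $F$ is Lipschitz, then $Z_F$ is an additive statistic, and the number $m$ of
Theorem~\ref{thm:main} equals $2\mu_{Haar}(F)$.
\end{lemma}

\begin{proof}
Let $\xi\in I_w$ be irrational, with $|w|=k$. Put $\xi_k=T^{2k}\xi$ and
$c_k=q_{2k-1}e^{-r_k(\xi)}\in[0,1]$. By \eqref{eq:r} and direct multiplication,
$\gamma_wu_{\xi_k}=u_\xi\,a(2r_k(\xi))\,v_{c_k}$. Therefore
\begin{equation}\label{eq:shadow}
x_0u_\xi\,a(2r_k(\xi)+t)=x_0u_{\xi_k}a(t)\,v_{-c_ke^{-t}} .
\end{equation}
Write $S(\xi,t)=\int_0^tF(x_0u_\xi a(t'))\,dt'$. By \eqref{eq:shadow},
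\begin{equation}\label{eq:cocycle}
\lim_{t\to\infty}\big(S(\xi,2r_k(\xi)+t)-S(\xi_k,t)\big)
=S(\xi,2r_k(\xi))+\int_0^\infty\Theta_k(\xi,t)\,dt,
\end{equation}
where
\[
\Theta_k(\xi,t)=F(x_0u_{\xi_k}a(t)v_{-c_ke^{-t}})-F(x_0u_{\xi_k}a(t))
=O(e^{-t}).
\]
Let $f(\xi)$ be the value of \eqref{eq:cocycle} for $k=1$. The left side
telescopes, so its value for general $k$ is $f_k(\xi)$. Thus
$f_k(\xi)=S(\xi,2r_k(\xi))+O(1)$.

We have $a(-t)u_sa(t)=u_{se^t}$. Also $\xi$ lies within $K(w)^{-2}$ of the
rational $w$, and $r_k(\xi)=\ln K(w)+O(1)$. Hence
$S(\xi,2r_k(\xi))=Z_F(w)+O(1)$, and so $Z_F(w)=f_k(\xi)+O(1)$.

To see that $f$ is a potential, note first that $|f|\ll1+r$. Let $\xi,\xi'$ have
the same first letter $b$, and put $\delta=|\xi_1-\xi_1'|$. Then
$|\xi-\xi'|\le\delta K(b)^{-2}$, and the values of $r$ and of $c_1$ at the two
points differ by at most $\delta$. So the terms $S(\cdot,2r(\cdot))$ differ by
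$O(\delta)$, while
\[
|\Theta_1(\xi,t)-\Theta_1(\xi',t)|\ll\min(e^{-t},\delta e^t).
\]
Hence $|f(\xi)-f(\xi')|\ll\sqrt\delta$. If $\xi,\xi'$ share $k$ letters then
$\delta\le4^{1-k}$, as required.

Finally, $f_k/r_k\to m$ almost everywhere, by the ergodic theorem for $T^2$.
Almost every point of $X_2$ has forward time average of $F$ equal to
$\mu_{Haar}(F)$. The set of such points is invariant under all $a(t)$ and $v_c$,
so it contains $x_0u_\xi$ for almost every $\xi$. Hence $m=2\mu_{Haar}(F)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geo} and Corollary~\ref{cor:subsets}]
The dichotomy follows from Lemma~\ref{lem:flow} and Theorem~\ref{thm:main}. The
lattice $x_0u_{1/q}a(t)$ contains the vector $(e^{-t/2},e^{t/2}/q)$. So
$Z_F(1/q)=O(1)$ when $F$ has compact support, which gives the last claim of the
theorem.

The corollary is trivial in the bounded case. Otherwise let $\bar X$ be the mean
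of $X_q$ over $\Lambda$. Jensen's inequality and \eqref{eq:subg} give
$\exp(c\bar X^2)\ll\varphi(q)/|\Lambda|$, which is the required bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:heavy}]
We show that the three laws are asymptotically the same for all denominators
$q'\in[q/L,q]$, where $L=\ln q$. All estimates below are uniform in $q'$.

We work with even expansions, which changes the maximum, the sum and the
alternating sum of the digits by $O(1)$. By the formula of Barkan and Hickerson
\cite{Hi}, $12D(p/q)=\sum_j(-1)^{j+1}a_j+O(1)$.

Take $\eps=L^{-1/60}$, and let $Q,n$ be as in \eqref{eq:n}. Let $E$ be the union
of the $I_w$ with $|w|=n$ and $q^{1/2-2\eps}\le K(w)\le Q$. By
Corollary~\ref{cor:tail}, $|E|=1-o(1)$. Since $Q^2\le(q')^{1-\eps/2}$ and
$\eps^{30}L=\sqrt L$, Theorem~\ref{thm:indep} applies modulo $q'$, with error
$o(1)$, to all unions of the intervals making up $E$. Integrating over level
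sets extends it to bounded functions which are constant on these intervals and
vanish off $E$. In particular $s,s^*\in E$ with $\PP_{q'}$-probability $1-o(1)$.

Suppose $s,s^*\in E$, and let $w,w'$ be the first $n$ letters of $s,s^*$. As
$2Q^2<q'$, the word of $s$ has the form $w\,\kappa\,(w')^*$. Each digit
$a_{j+1}$ of $\kappa$ has $q^{1/2-2\eps}\le q_j\le q^{1/2+2\eps}$, and these
$q_j$ are distinct. By Lemma~\ref{lem:digit}, the sum of
$\min(a_{j+1},\lfloor L\rfloor)$ over the digits of $\kappa$ has expectation at
most
\[
\frac{q'}{\varphi(q')}\sum_{q^{1/2-2\eps}\le k\le q^{1/2+2\eps}}\ \
\sum_{1\le H\le L}\frac2{Hk}\ll\eps L(\ln L)^2 .
\]
So with probability $1-o(1)$ this sum is at most $\sqrt\eps L$. In that case the
truncation has no effect, and the digits of $\kappa$ sum to $o(L)$.

Let $V$ be the sum or the alternating sum of the digits. We have shown that
$V(s)=V(w)+V((w')^*)+o(L)$ with probability $1-o(1)$. Theorem~\ref{thm:indep}
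now gives, for fixed real $t$,
\[
\EE_{q'}e^{itV/L}=\sum_w|I_w|e^{itV(w)/L}\cdot\sum_w|I_w|e^{itV(w^*)/L}+o(1),
\]
where both sums run over the words defining $E$. Similarly, for fixed $t>0$, the
probability $\PP_{q'}(\max_ja_j\le tL)$ equals $(\sum|I_w|)^2+o(1)$. Here the
sum is over those of the words whose digits are all at most $tL$.

The main terms do not depend on $q'$. Denominators below $q/L$ account for a
proportion $o(1)$ of the reduced fractions with denominator at most $q$. So each
of these quantities has, up to $o(1)$, the same value under $\PP_q$ as under the
uniform measure on all those fractions. The theorem follows from the averaged
results of \cite{He91,BD,Vd} and L\'evy's continuity theorem.
\end{proof}

\appendix
\section{The proof of Lemma~\ref{lem:few}}\label{app}

We follow the scheme of Bourgain and Gamburd \cite{BG}, keeping all constants
independent of $N$. Two published results are used.

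\begin{theorem}[{Helfgott \cite[Key Proposition]{Hel}}]\label{thm:helf}
For every $\gamma>0$ there is $J$ such that $S^J=G_\ell$ for every prime $\ell$
and every symmetric generating set $S\ni1$ of $G_\ell$ with $|S|\ge\ell^\gamma$.
\end{theorem}

\begin{theorem}[{\cite{BG}; see \cite[Lemma 1.4.1]{Tao}}]\label{thm:BSG}
There is an absolute $C_2$ with the following property. Let $\mu$ be a symmetric
probability measure on a finite group, let $A\ge2$, and suppose that
$\|\mu*\mu\|_2>A^{-1}\|\mu\|_2$. Then there are a symmetric set $H\ni1$ and an
element $g$ such that
\[
|H|\le A^{C_2}\|\mu\|_2^{-2},\qquad\mu(gH)\ge A^{-C_2},\qquad
|H^j|\le A^{C_2j}|H|\quad(j\ge1).
\]
\end{theorem}

\begin{lemma}[Escape from subgroups]\label{lem:escape}
There is an absolute $c_1>0$ such that the following holds for large $d$ and
$16\le N\le d^{c_1}$. Put $n_0=\lfloor c_1\ln d/\ln N\rfloor$. For every prime
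$\ell>d^{1/4}$ and every $n\ge n_0$, the image of $\mu_N^{*n}$ in $G_\ell$ gives
mass at most $d^{-c_1/4}$ to each coset of each proper subgroup.
\end{lemma}

\begin{proof}
The matrices $u_2,v_2$ freely generate a group $\mathsf F$. Let $\varrho$ be its
left regular representation. Let $W$ be the set of reduced words beginning with
a nonzero power of $u_2$, and let $\Pi$ be the projection onto $\ell^2(W)$. The
sets $u_{2i}(\mathsf F\setminus W)$, $1\le i\le N$, are pairwise disjoint, and
so are the sets $v_{-2j}W$, $1\le j\le N$. Hence both
$\frac1N\sum_i\varrho(u_{2i})(1-\Pi)$ and $\Pi\frac1N\sum_j\varrho(v_{2j})$ have
norm at most $N^{-1/2}$ (this is Powers' averaging argument). It follows that
$\|\varrho(\alpha_N)\|\le2N^{-1/2}$, and so
$\|\varrho(\mu_N)\|\le4/N\le N^{-1/2}$.

Let $\langle z\rangle$ be a cyclic subgroup of $\mathsf F$. Testing
$\varrho(\mu_N^{*n})$ on the indicator of $\{z^i:|i|\le k\}$ and letting
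$k\to\infty$ gives
\begin{equation}\label{eq:cyclic}
\mu_N^{*n}(\langle z\rangle)\le N^{-n/2}.
\end{equation}

By Dickson's classification, a proper subgroup $H<G_\ell$, $\ell\ge5$, is
metabelian or has exponent dividing $120$. So the nontrivial word
\[
\Omega(z_1,z_2)=\big[[z_1^{120},z_2^{120}],[z_1^{120},z_2^{-120}]\big]
\]
is a law in $H$. Let $k_0$ be its length, and set $c_1=1/(40k_0)$.

Suppose that $z_1,z_2$ lie in the support of $\mu_N^{*2n_0}$ and reduce into
$H$. Matrices in the support of $\mu_N$ have norm at most $(2N+1)^3\le N^4$.
Therefore $\|\Omega(z_1,z_2)\|\le N^{8n_0k_0}\le d^{1/5}<\ell-1$. As
$\Omega(z_1,z_2)\equiv I\pmod\ell$, we get $\Omega(z_1,z_2)=I$. Two noncommuting
elements of a free group satisfy no nontrivial relation, so $z_1$ and $z_2$
commute. All such elements thus lie in one cyclic subgroup, and
\eqref{eq:cyclic} gives
\[
\mu_N^{*2n_0}(H)\le N^{-n_0}\le d^{-c_1/2}.
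\]
By symmetry, $\mu_N^{*n_0}(gH)^2\le\mu_N^{*2n_0}(H)$. Further convolution does
not increase the largest mass of a coset.
\end{proof}

The next lemma adds one prime factor to the modulus. Arguments of this kind
appear in the work of Bourgain and Varj\'u \cite{BV}.

\begin{lemma}[Lifting]\label{lem:lift}
There is an absolute $J$ with the following property. Let $\ell\ge5$, and let
$S\ni1$ be a symmetric subset of $G_{k\ell}$ which maps onto both $G_k$ and
$G_\ell$. Then $S^J=G_{k\ell}$.
\end{lemma}

\begin{proof}
Let $\cN$ be the kernel of $G_{k\ell}\to G_k$. Since $G_{k\ell}=\cN S$, it is
enough to show that a bounded power of $S$ contains $\cN$. Conjugation on $\cN$
factors through $G_\ell$. So if $z\in S^3\cap\cN$, then $S^5$ contains the
conjugacy classes of $z$ and $z^{-1}$.

Suppose first that $\ell\nmid k$, so that $\cN\cong G_\ell$. If
$S^3\cap\cN\subset\{\pm1\}$, then $(s\bmod k)\mapsto\pm(s\bmod\ell)$, for
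$s\in S$, is a well defined homomorphism of $G_k$ onto $\PSL_2(\FF_\ell)$. This
is impossible, because the nonabelian composition factors of $G_k$ are groups
$\PSL_2(\FF_{\ell'})$ with $\ell'\mid k$. So $S^3$ contains a noncentral
$z\in\cN$. Its conjugacy class generates $\cN$ and has at least $\ell$ elements,
and Theorem~\ref{thm:helf} finishes this case.

Suppose now that $\ell\mid k$, so that
$\cN=\{1+kX\}\cong\mathfrak{sl}_2(\FF_\ell)$. If $S^3\cap\cN$ is trivial, then
$S$ is a subgroup mapping isomorphically onto $G_k$. The element $s\in S$ above
$u_1$ then satisfies $s^k=1$. Write $s=1+Y$, and let $\ell^j$ exactly divide
$k$. We have $Y\equiv E_{12}$ and $Y^2\equiv0$ modulo $\ell$. As $\ell\ge5$, the
binomial theorem gives $s^\ell\equiv1+\ell E_{12}\pmod{\ell^2}$. Taking further
powers gives $s^k\equiv1+kE_{12}\pmod{\ell^{j+1}}$, a contradiction.

So $S^5$ contains a nonzero adjoint orbit and its negative. The adjoint
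representation is irreducible, so this orbit contains some $X$ with bottom left
entry $c\ne0$. Then
\[
\Ad(u_t)X+\Ad(u_{-t})X-2X=-2ct^2E_{12}.
\]
Every element of $\FF_\ell$ is a sum of two squares, so a bounded power of $S$
contains the line $\FF_\ell E_{12}$ and all its conjugates. Three of these lines
span $\mathfrak{sl}_2(\FF_\ell)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:few}]
Let $c_1,n_0$ be as in Lemma~\ref{lem:escape}, and let $\delta>0$ be a small
absolute constant with $C_2\delta\le c_1/8$. Let $\mu$ be the image of
$\mu_N^{*n}$ in $G_d$, where $n\ge n_0$. We claim that
\begin{equation}\label{eq:flat}
\|\mu\|_2^2>d^{-8/3}\quad\Longrightarrow\quad
\|\mu*\mu\|_2\le d^{-\delta}\|\mu\|_2 .
\end{equation}
If this fails, let $H$ be the set given by Theorem~\ref{thm:BSG} with
$A=d^\delta$. Then $\mu(gH)\ge d^{-c_1/8}$. By Lemma~\ref{lem:escape}, for each
prime $\ell\mid d$ the image of $H$ generates $G_\ell$ and has at least
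$d^{c_1/8}\ge\ell^{c_1/8}$ elements. By Theorem~\ref{thm:helf}, a bounded power
of $H$ maps onto each such $G_\ell$.

Counted with multiplicity, $d$ has at most three prime factors. At most two
applications of Lemma~\ref{lem:lift} therefore give $H^{J'}=G_d$, where $J'$ is
absolute and does not depend on $\delta$. Hence
\[
d^3/2\le|H^{J'}|\le d^{C_2\delta(J'+1)}\,d^{8/3}.
\]
This is false when $\delta$ is small and $d$ is large, which proves
\eqref{eq:flat}.

Apply \eqref{eq:flat} with $n=n_0,2n_0,4n_0,\dots$. After at most $2/\delta$
doublings the squared norm is at most $d^{-8/3}$. This proves the lemma with
$C_1=2^{2/\delta}c_1$.
\end{proof}

\end{document}
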